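\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Disc potentials and polynomial inscriptions]
{Disc potentials and \\ polynomial inscriptions in Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Greene and Lobb that, for every $n\geq 2$, any $2n$ points on a circle can be mapped into any smooth Jordan curve by a non-constant polynomial of degree at most $n-1$. It is enough that the curve be of class $C^1$. When the points are the vertices of two regular $n$-gons, we prove the same for every rectifiable Jordan curve. The polynomials in question are intersection points of two Lagrangian tori, whose Floer complex is a matrix factorization of the difference of their disc potentials. If the constants were the only intersection points, the leading part of this difference would be divisible by a certain binomial. The classification of holomorphic discs shows that it is not.
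\end{abstract}

\maketitle

\section{Introduction}
The square peg problem of Toeplitz asks whether every Jordan curve in the plane contains the vertices of a square (see the survey \cite{M}). Symplectic geometry has recently become the main tool for questions of this kind. Greene and Lobb proved that a smooth Jordan curve contains a similar copy of every rectangle \cite{GL1}, and then of every cyclic quadrilateral \cite{GL2}. They went on to study rough curves by Floer homology \cite{GL3}, and Asano and Ike \cite{AI} proved by microlocal sheaf theory that every rectifiable Jordan curve inscribes every rectangle.

An orientation preserving similarity is a polynomial of degree one, and in \cite{GL4} Greene and Lobb posed the problem in higher degree. Let $Q\subset\CC$ be a set of $2n$ points on a circle, with $n\geq 2$, and let $\gamma\subset\CC$ be a Jordan curve. By an {\it inscription} of $Q$ in $\gamma$ we mean a non-constant polynomial $p\in\CC[z]$ of degree at most $n-1$ with $p(Q)\subset\gamma$. This is a system of $2n$ real equations in $2n$ real unknowns. They conjectured that an inscription exists whenever $\gamma$ is smooth. The case $n=2$ is \cite{GL2}. In \cite{GL4} they proved the case $n=3$, using the theorem of Fukaya and Irie on aspherical Lagrangian submanifolds \cite{F}, \cite{I}. They also proved the conjecture, by Floer homology, when $Q$ is a {\it pinwheel}, that is, the set of vertices of two regular $n$-gons on the same circle. To our knowledge no other case was known.

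In this paper we prove the conjecture: {\it every set of $2n$ concyclic points has an inscription in every Jordan curve of class $C^1$} (Theorem \ref{main}). Already for $n=2$ this fails for curves with corners unless $Q$ is special. We also prove that {\it every pinwheel has an inscription in every rectifiable Jordan curve} (Theorem \ref{rect}). The second statement contains both the pinwheel theorem of \cite{GL4} and, for $n=2$, the theorem of \cite{AI} quoted above.

As observed in \cite{GL4}, the polynomials with $p(Q)\subset\gamma$ are the intersection points of two Lagrangian tori $L_0,L_1$ in $\CC^n$, which meet cleanly along the circle of constant polynomials. There are two difficulties in finding another intersection point. The Lagrangian obtained by surgery along the circle is not aspherical for $n\geq4$. Also, for general $Q$ the tori are not monotone and their Floer differential does not square to zero.

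We use disc potentials. Cho \cite{C} showed, by a divisor equation for discs, that the Floer products of a toric fiber are the derivatives of its potential, the generating function of the discs of Maslov index two. Thus Floer theory remembers the potential as a function, even when Floer cohomology vanishes. We also treat the potential as a function: every holomorphic curve is weighted by its boundary class, and we give the two tori independent variables. The square of the Floer differential is then the difference of the two potentials. We show that if two Lagrangians meet only along a suitable clean torus, the leading part of this difference must vanish on all pairs of local systems which agree along the intersection (Theorem \ref{clean}). For $L_0$ and $L_1$ the leading part is a sum of distinct variables, and it does not vanish there. For rectifiable curves we apply the same reasoning to the strips of small area, and combine it with a computation of the type used for Seidel elements \cite{MT}. In the last section we extend the first theorem to rational functions with prescribed poles, and to monotone Lagrangian tori in $\CC^m$ in place of $\gamma$.

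The tori of Section \ref{sec:tori} are those of Greene and Lobb, and the use of action to exclude shrinking inscriptions comes from \cite{GL3} and \cite{AI}. The formula for the square of the differential is due to Oh \cite{O}; see \cite{KL} and \cite{CHL} for its reading as a matrix factorization. The truncation at the least area of a disc follows \cite{Che} and \cite{TV}. We count modulo two and use no virtual techniques.

\section{Floer complex of a pair of Lagrangian submanifolds}\label{sec:floer}
In this section we recall the Floer complex in the truncated form that we need. Let $V$ be a Hermitian vector space with K\"ahler form $\omega=d\lambda$, where $\lambda$ is the radial primitive. Almost complex structures are $\omega$-compatible and standard outside a compact set. Hence the curves we consider stay in a compact set, and there are no holomorphic spheres. Lagrangian submanifolds are closed, connected and oriented. We identify $H_2(V,L)$ with $H_1(L)$ and write $\omega(a)=\int_a\lambda$ for $a\in H_1(L)$.

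\begin{definition}
Let $\nu>0$. A pair $(L,J)$ is {\it $\nu$-regular} if every non-constant $J$-holomorphic disc on $L$ of area at most $\nu$ has area exactly $\nu$, has Maslov index two, and is Fredholm regular.

In this case, for $\omega(a)=\nu$, the moduli space $\CM_1(a)$ of discs in class $a$ with one boundary marked point is a closed manifold of dimension $\dim L$. Let $n_a\in\ZZ_2$ be the degree of $ev:\CM_1(a)\to L$. The {\it leading potential} is
$$W_L=\sum_{\omega(a)=\nu}n_a\,e^a\in\ZZ_2[H_1(L)].$$
\end{definition}

By Gromov compactness only finitely many classes of bounded area contain holomorphic discs. So the sum is finite, and there is $\nu'>\nu$ such that no disc has area in $(\nu,\nu']$. If there is no disc of area $\nu$, then $W_L=0$.

Now let $(L_0,J_0)$ and $(L_1,J_1)$ be $\nu$-regular with the same $\nu$, and choose $\nu'$ for both. We put
$$H=H_1(L_0)\oplus H_1(L_1),\qquad R=\ZZ_2[H],\qquad W=W_{L_0}+W_{L_1}\in R.$$
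Note that the two summands of $W$ involve different variables. The homomorphism $\omega(a_0,a_1)=\omega(a_0)+\omega(a_1)$ grades $R$, and every free $R$-module with a basis, by real numbers. We call this grading the {\it weight}, and denote by $v(c)$ the least weight occurring in an element $c$, with $v(0)=\infty$.

Choose a compactly supported, $C^\infty$-small Hamiltonian diffeomorphism $\phi$ such that $L_0$ is transversal to $\phi(L_1)$. For generic $\phi$, every $x\in L_0\cap\phi(L_1)$ is a regular value of the evaluation maps of $L_0$, and $\phi^{-1}(x)$ is a regular value of those of $L_1$. Fix a path of almost complex structures from $J_0$ to $J_1$, and let $J_t'$ be a generic path close to it from $J_0$ to $\phi_*J_1$. A {\it strip} from $x$ to $y$ is a finite energy solution $u:\RR\times[0,1]\to V$ of
$$\partial_su+J'_t(u)\partial_tu=0,\qquad u(s,0)\in L_0,\quad u(s,1)\in\phi(L_1),$$
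with limits $x$ at $-\infty$ and $y$ at $+\infty$. All strips are Fredholm regular \cite{FHS}, \cite{O}. In particular, non-constant strips have positive index.

Fix a point $*\in L_0\cap L_1$. For each $x\in L_0\cap\phi(L_1)$ choose a path $c_0(x)$ in $L_0$ from $*$ to $x$, and a path $c_1(x)$ in $L_1$ from $*$ to $\phi^{-1}(x)$. Define the action by
$$\CA(x)=\int_{c_0(x)}\lambda-\int_{c_1(x)}\lambda.$$
Orient the two boundary arcs of a strip $u$ as its boundary, move the second one to $L_1$ by $\phi^{-1}$, and close them up with these paths. This gives a class $[u]\in H$. Since $\phi^*\lambda-\lambda$ is the differential of a small function, Stokes' theorem gives
\begin{equation}\label{area}
\int u^*\omega=\omega([u])+\CA(y)-\CA(x)+o(1).
\end{equation}
Here and below $o(1)$ tends to zero as $\phi$ tends to the identity, uniformly in $u$. The following will be verified in both of our applications.

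\begin{assumption}\label{assump}
Every strip satisfies $\omega([u])\geq0$ and $\left|\int u^*\omega-\omega([u])\right|<\nu'-\nu$.
\end{assumption}

\begin{definition}
Let $C$ be the free $R$-module on $L_0\cap\phi(L_1)$, with the parity given by the sign of the intersection. Define an odd $R$-linear map by
$$dx=\sum_y\sum_u e^{[u]}\,y,$$
where $u$ runs over the strips from $x$ to $y$ of index one with $\omega([u])\leq\nu$, up to translation.
\end{definition}

\begin{prop}[cf.\ \cite{O}]\label{square}
Under Assumption \ref{assump}, the above sum is finite, and
\begin{equation}\label{mf}
d^2=W\cdot\mathrm{id}\quad\text{modulo terms of weight greater than }\nu.
\end{equation}
\end{prop}
\begin{proof}
This is Oh's argument, in which the area bound takes the place of monotonicity. Fix $x$, $y$ and $h\in H$ with $\omega(h)\leq\nu$. Consider a Gromov limit of strips from $x$ to $y$ of class $h$ and index at most two. It is a broken strip with disc bubbles, of total area less than $\nu'$. The bubbles are holomorphic for $J_0$ or $\phi_*J_1$, so each non-constant bubble has area $\nu$ and Maslov index two.

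In index one there is therefore neither bubbling nor breaking. Only finitely many classes $h$ occur, so the sum is finite.

In index two the possible degenerations are a pair of strips of index one, and, if $x=y$, a constant strip with one disc attached. In the first case both strips have weight in $[0,\nu]$ by Assumption \ref{assump}, so such pairs are counted by the coefficient of $e^hy$ in $d^2x$. In the second case the disc is regular and $x$ is a regular value of the evaluation map, so such discs are counted by the coefficient of $e^h$ in $W$. By the gluing theorems of \cite{O} and its addendum, each of these configurations is exactly one end of the one-dimensional moduli space. The number of ends is even.
\end{proof}

\section{Floer cycles of a clean intersection}
In this section we assume that $L_0$ and $L_1$ intersect cleanly, that $K=L_0\cap L_1$ is a torus, and that
$$\iota:H_1(K)\to H,\qquad \iota(a)=(a,-a)$$
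is injective. Let $G=H/\iota H_1(K)$. We will show that $W$ vanishes in $\ZZ_2[G]$. The simplest case shows what happens.

\begin{example}\label{circle}
Let $L_0=L_1$ be a circle in $\CC$, so that $W=X+Y$ with one variable for each copy. After a perturbation the two circles meet at two points $P,P'$, and they bound two thin crescents and one large lens. With a suitable choice of paths,
$$dP'=(1+X/Y)\,P,\qquad dP=Y\,P'.$$
The factor $1+X/Y$ comes from the crescents, which lie near $K$. It divides $W$ because $d^2=W$, and it vanishes in $\ZZ_2[G]$, where $X=Y$.
\end{example}

In general, choose a neighborhood $N$ of $K$ such that $N$, $N\cap L_0$ and $N\cap L_1$ deformation retract onto $K$, and a smaller neighborhood $N'$ with closure in $N$. As $\phi$ tends to the identity, the intersection points approach $K$. We let $c_0(x)$ and $c_1(x)$ follow the same path in $K$ and end with short paths. Then $\CA(x)=o(1)$.

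\begin{lemma}\label{gap}
There is $\delta>0$ with the following property. If $\phi$ is small and $J'_t$ is close to the fixed path, then every strip $u$ either lies in $N'$ and has $[u]\in\iota H_1(K)$, or has $\omega([u])\geq\delta$.
\end{lemma}
\begin{proof}
By the mean value inequality, including its boundary version \cite[Section 4.3]{MS}, $\sup|du|$ tends to zero with the area of $u$. The constants are uniform for $\phi$ and $J'_t$ near the fixed data. Each segment $u(\{s\}\times[0,1])$ joins $L_0$ to $\phi(L_1)$, and if it is short enough it lies in $N'$. Hence there is $\delta>0$ such that strips of area less than $2\delta$ lie in $N'$. For a strip in $N'$, the sum of the two boundary loops is null-homologous in $N$, so $[u]\in\iota H_1(K)$. For the other strips, (\ref{area}) gives $\omega([u])\geq2\delta+o(1)\geq\delta$.
\end{proof}

Since $\omega$ vanishes on $\iota H_1(K)$, Assumption \ref{assump} holds for small $\phi$. We write
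$$d=d_0+d_+,$$
where $d_0$ counts the strips in $N'$. It preserves weights, while $v(d_+c)\geq v(c)+\delta$. Moreover $(C,d_0)=C_{loc}\otimes_{\ZZ_2[H_1(K)]}R$, where $C_{loc}$ is the local Floer complex of $K$ over $\ZZ_2[H_1(K)]$. We recall its homology.

\begin{theorem}[Po\'zniak \cite{P}]\label{poz}
For small $\phi$, the homology of $C_{loc}$ is isomorphic, up to a shift of parity, to the homology $H_*(K;\ZZ_2[H_1(K)])$ with local coefficients.
\end{theorem}

This is stated with constant coefficients in \cite[Theorem 3.4.11]{P}. The proof shows that local Floer homology is invariant under continuation, and that for a model choice of $\phi$ and $J'_t$ the local strips correspond to the gradient lines of a Morse function on $K$. Both steps take place inside $N$ and respect homotopy classes of paths in $K$, so they apply without change to local coefficients.

As $K$ is a torus, the homology in Theorem \ref{poz} is that of its universal cover, namely $\ZZ_2$ in a single degree. As $\iota$ is injective, $R$ is free over $\ZZ_2[H_1(K)]$. Therefore
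\begin{equation}\label{loc}
H(C,d_0)\cong\ZZ_2[G]
\end{equation}
as an $R$-module, and it lies in one parity, which we call even. The element $1\in\ZZ_2[G]$ is represented by an even $d_0$-cycle $P$ of weight zero. It need not be a cycle for $d$, and, as in \cite[Section 4]{C}, we add correction terms to it.

\begin{prop}\label{correction}
There is an even element $\Psi\in C$ with $v(\Psi-P)>0$ and $v(d\Psi)\geq\nu$.
\end{prop}
\begin{proof}
We start with $\Psi=P$, for which $v(d\Psi)\geq\delta$. Suppose that $c=d\Psi$ has $a=v(c)\in[\delta,\nu)$, and put $b=\min(\nu,a+\delta)$. By (\ref{mf}),
$$v(d_0c)=v(d^2\Psi-d_+c)\geq b.$$
Let $c'$ be the part of $c$ of weight less than $b$. Since $d_0$ preserves weights, $d_0c'=0$. The element $c'$ is odd, so by (\ref{loc}) we have $c'=d_0c''$ for an even $c''$, which we may take with $v(c'')\geq a$. Then
$$d(\Psi-c'')=(c-c')-d_+c''$$
has only weights at least $b$. We replace $\Psi$ by $\Psi-c''$ and repeat. Each step either reaches $\nu$ or gains $\delta$, so the process stops.
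\end{proof}

\begin{theorem}\label{clean}
Let $(L_0,J_0)$ and $(L_1,J_1)$ be $\nu$-regular. Suppose that $L_0\cap L_1$ is a clean intersection along a torus $K$, and that $\iota:H_1(K)\to H$ is injective. Then the image of $W$ in $\ZZ_2[H/\iota H_1(K)]$ is zero.
\end{theorem}
\begin{proof}
Let $\Psi$ be as in Proposition \ref{correction}, and let $c_\nu$ be the part of $d\Psi$ of weight $\nu$. The part of $d(d\Psi)$ of weight $\nu$ is $d_0c_\nu$. By (\ref{mf}) it is also $WP$. Hence $W$ annihilates the class of $P$, which is the element $1$ in (\ref{loc}).
\end{proof}

\section{Inscriptions in $C^1$ curves}\label{sec:tori}
After a similarity we may assume that $Q$ consists of the points $q_j=e^{i\theta_j}$ with $0\leq\theta_1<\cdots<\theta_{2n}<2\pi$. Let $V$ be the space of complex polynomials of degree at most $n-1$.

\subsection{Two Lagrangian tori}
We first recall the construction of \cite{GL4}, with proofs.

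\begin{lemma}\label{weights}
There are positive numbers $w_1,\dots,w_{2n}$ such that for all $p\in V$,
\begin{equation}\label{norm}
\sum_{j\ \mathrm{odd}}w_j|p(q_j)|^2=\sum_{j\ \mathrm{even}}w_j|p(q_j)|^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $b_j=\prod_{k\neq j}\big(\sin\frac{\theta_j-\theta_k}{2}\big)^{-1}$. Exactly $2n-j$ factors are negative, so $w_j=(-1)^jb_j$ is positive. Let $\Pi(z)=\prod_k(z-q_k)$. From
$$q_j-q_k=2i\,e^{i(\theta_j+\theta_k)/2}\sin\tfrac{\theta_j-\theta_k}{2}$$
we get $b_j=B\,q_j^{n-1}/\Pi'(q_j)$, with $B$ independent of $j$. For $|m|\leq n-1$, the form $z^{m+n-1}dz/\Pi(z)$ has poles only at $Q$, so the residue theorem gives $\sum_jb_jq_j^m=0$. On the unit circle $|p|^2$ is a linear combination of these powers $z^m$.
\end{proof}

\begin{lemma}\label{real}
If $h\in V$ is real at every point of $Q$, then $h$ is constant.
\end{lemma}
\begin{proof}
The function $\im h(e^{it})$ is a trigonometric polynomial of degree at most $n-1$ with $2n$ zeros, so it vanishes. By the maximum principle $\im h=0$ on the unit disc.
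\end{proof}

We give $V$ the Hermitian norm whose square is (\ref{norm}). By Lagrange interpolation, the values $z_j=p(q_j)$ with $j$ odd are complex linear coordinates on $V$, and so are the values with $j$ even. If $\omega_0$ is the area form of $\CC$, then
$$\omega=\sum_{j\ \mathrm{odd}}w_j\,z_j^*\omega_0=\sum_{j\ \mathrm{even}}w_j\,z_j^*\omega_0.$$

\begin{definition}\label{tori}
For a smooth Jordan curve $\gamma$, we define
\begin{align*}
L_0&=\{p\in V\mid p(q_j)\in\gamma\text{ for all odd }j\},\\
L_1&=\{p\in V\mid p(q_j)\in\gamma\text{ for all even }j\}.
\end{align*}
We denote by $\Delta\subset L_0\cap L_1$ the circle of constant polynomials with value in $\gamma$.
\end{definition}

Each $L_i$ is the product $\gamma^n$ in its own coordinates, hence a Lagrangian torus. The inscriptions are the points of $(L_0\cap L_1)\setminus\Delta$. At the constant $\gamma(t)$, a vector $h\in V$ is tangent to both tori exactly when $h(Q)\subset\RR\gamma'(t)$. By Lemma \ref{real} it is then tangent to $\Delta$. So the intersection is clean along $\Delta$.

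\subsection{Computation of the potential}
Let $A$ be the area enclosed by $\gamma$. Let $\ell_j\in H$ be the class of the loop along which $z_j$ goes once counter-clockwise around $\gamma$, while the other coordinates of the same parity are fixed. Then $\ell_1,\dots,\ell_{2n}$ is a basis of $H$, and
\begin{equation}\label{diag}
\omega(\ell_j)=w_jA,\qquad \iota([\Delta])=\ell_1-\ell_2+\cdots+\ell_{2n-1}-\ell_{2n}.
\end{equation}

\begin{prop}[cf.\ \cite{CO}]\label{pot}
Let $w=\min_jw_j$ and $\nu=wA$. With the standard complex structure, both $L_0$ and $L_1$ are $\nu$-regular, and
$$W=\sum_{j\,:\,w_j=w}e^{\ell_j}.$$
\end{prop}
\begin{proof}
Let $f$ be a Riemann map of the region bounded by $\gamma$; it extends to a diffeomorphism of the closures. Each coordinate $z_j$ of a holomorphic disc on $\gamma^n$ is either constant or a proper map onto this region. In the second case it is the composition of $f$ with a finite Blaschke product. If the degrees are $k_j\geq0$, the disc has area $\sum k_jw_jA$ and Maslov index $2\sum k_j$. Its linearized operator is a direct sum of rank one Riemann--Hilbert problems of non-negative Maslov index, so it is surjective. The non-constant discs of area at most $\nu$ are those in the classes $\ell_j$ with $w_j=w$. For such a class, $ev$ is a diffeomorphism from $\CM_1(\ell_j)$ to the torus.
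\end{proof}

We can now prove the conjecture. A Jordan curve of class $C^1$ means a $C^1$ embedding of the circle.

\begin{theorem}\label{main}
Let $n\geq2$, let $Q\subset\CC$ be a set of $2n$ points on a circle, and let $\gamma\subset\CC$ be a Jordan curve of class $C^1$. Then there is a non-constant polynomial $p$ of degree at most $n-1$ with $p(Q)\subset\gamma$.
\end{theorem}
\begin{proof}
Suppose first that $\gamma$ is smooth and has no inscription. Then $L_0\cap L_1=\Delta$ is a clean circle, and $\iota$ is injective by (\ref{diag}). By Theorem \ref{clean}, $W$ vanishes in $\ZZ_2[G]$, where
$$G=\ZZ^{2n}/(\ell_1-\ell_2+\cdots+\ell_{2n-1}-\ell_{2n}).$$
A non-zero multiple of this relation has $2n\geq4$ non-zero coordinates, so the $\ell_j$ are distinct in $G$. By Proposition \ref{pot}, the image of $W$ is a non-empty sum of distinct elements of $G$. This is a contradiction.

Now let $\gamma$ be of class $C^1$. Choose smooth embeddings $\gamma_k$ converging to $\gamma$ in $C^1$, and inscriptions $p_k$, with $p_k(q_j)=\gamma_k(t_{kj})$. A subsequence converges to some $p\in V$ with $p(Q)\subset\gamma$. Suppose that $p$ is a constant $\gamma(t_0)$. Then $t_{kj}\to t_0$ for every $j$, and
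$$p_k(q_j)-p_k(q_1)=(t_{kj}-t_{k1})\big(\gamma'(t_0)+\varepsilon_{kj}\big),\qquad\varepsilon_{kj}\to0.$$
The polynomials $p_k-p_k(q_1)$ are non-zero. After dividing them by their norms and passing to a subsequence, we obtain a limit $h\neq0$ with $h(q_1)=0$ and $h(Q)\subset\RR\gamma'(t_0)$. This contradicts Lemma \ref{real}. Hence $p$ is an inscription.
\end{proof}

\section{Inscriptions in rectifiable curves}
In this section $Q$ is a pinwheel. Let $\zeta=e^{2\pi i/n}$. We may assume that the points of odd index are the $\zeta^k$ and the points of even index are the $e^{i\theta}\zeta^k$, where $0<\theta<2\pi/n$. For $p=\sum a_mz^m$ and any real $\tau$ we have $\sum_k|p(e^{i\tau}\zeta^k)|^2=n\sum_m|a_m|^2$, so we take all $w_j=1$.

\begin{theorem}\label{rect}
Let $n\geq2$, let $Q$ be a pinwheel with $2n$ points, and let $\gamma\subset\CC$ be a rectifiable Jordan curve. Then there is a non-constant polynomial $p$ of degree at most $n-1$ with $p(Q)\subset\gamma$.
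\end{theorem}

We assume throughout the section that $\gamma$ has no inscription. For a smooth approximation of $\gamma$, we will show that the weight zero part of the Floer complex is acyclic, and then exhibit a non-zero class in its homology.

\subsection{Smooth approximation}
Let $f$ be a Riemann map of the region bounded by $\gamma$, and put $\gamma_r(t)=f(re^{it})$. As $r\to1$, the smooth Jordan curves $\gamma_r$ converge uniformly to an injective parametrization of $\gamma$, and their lengths are bounded by a constant $\Lambda$ \cite[Theorems 2.6 and 6.8]{Pom}. After a translation, there is $\kappa>0$ such that the closed disc of radius $2\kappa$ about $0$ lies inside $\gamma_r$ for all $r$ near $1$. From now on $L_0,L_1,\Delta$ and $A$ refer to $\gamma_r$. In particular $\nu=A>4\pi\kappa^2$, we may take $\nu'=3A/2$, and $\omega(H)=A\ZZ$.

\begin{lemma}\label{near}
For every $\eta>0$ there is $\sigma(\eta)>0$ with the following property. If $r>1-\sigma(\eta)$, and $p\in L_0$, $p'\in L_1$ satisfy $\|p-p'\|\leq\sigma(\eta)$, then the $2n$ points $p(q_j)$, $j$ odd, and $p'(q_j)$, $j$ even, lie on an arc of $\gamma_r$ of diameter at most $\eta$.
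\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $r\to1$ and $\|p-p'\|\to0$. Along a subsequence $p$ and $p'$ converge to a polynomial which maps $Q$ into $\gamma$, and is therefore constant. By injectivity, the parameters of the $2n$ points converge to a single point of the circle. By uniform convergence, the short arcs containing them have diameters tending to zero.
\end{proof}

We make our choices in the following order. First choose $\epsilon>0$ with
\begin{equation}\label{eps}
8\sqrt\epsilon<\min\big(\kappa/10,\ \sigma(\kappa/10)\big).
\end{equation}
Note that $2\epsilon<\pi\kappa^2<A/4$. Next choose $0<\eta\leq\kappa/10$ with $n\eta\Lambda\leq\epsilon/4$. Then fix $r$ so close to $1$ that Lemma \ref{near} applies to both $\eta$ and $\kappa/10$. Finally take $\phi$ sufficiently small, and $J'_t$ so close to the standard structure that the associated metrics differ from the standard one by a factor of at most two.

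Let $x\in L_0\cap\phi(L_1)$. Lemma \ref{near}, applied to $x$ and $\phi^{-1}(x)$, gives an arc of diameter at most $\eta$. Choose a point $a$ on it. We let $c_0(x)$ and $c_1(x)$ follow the same path in $\Delta$ from $*\in\Delta$ to the constant $a$, and then move each coordinate monotonically along this arc. Up to $o(1)$, the action $\CA(x)$ is an integral over a closed loop, so we may compute it with the primitive
$$\frac12\sum_{j\ \mathrm{odd}}\im\big(\overline{(z_j-a)}\,dz_j\big)=\frac12\sum_{j\ \mathrm{even}}\im\big(\overline{(z_j-a)}\,dz_j\big).$$
The parts in $\Delta$ cancel, and each of the $2n$ coordinates contributes at most $\eta\Lambda/2$. Hence, for small $\phi$, we have by (\ref{area})
\begin{equation}\label{small}
|\CA(x)|\leq\epsilon/3,\qquad\Big|\int u^*\omega-\omega([u])\Big|\leq\epsilon.
\end{equation}
As $\omega([u])\in A\ZZ$, Assumption \ref{assump} holds. We have $d=d_0+d_1$, where $d_0$ and $d_1$ have weights $0$ and $A$, and Propositions \ref{square} and \ref{pot} give
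\begin{equation}\label{homotopy}
d_0^2=0,\qquad d_0d_1+d_1d_0=W=e^{\ell_1}+\cdots+e^{\ell_{2n}}.
\end{equation}
We denote by $\overline C$ the complex over $\ZZ_2$ obtained from $(C,d_0)$ by setting every $e^h$ equal to $1$.

\subsection{Strips of weight zero}
The constant in Lemma \ref{gap} depends on $r$, so we replace that lemma by a length--area argument.

\begin{lemma}\label{local}
If a strip $u$ has $\omega([u])=0$, then $[u]$ is a multiple of $\iota([\Delta])$.
\end{lemma}
\begin{proof}
By (\ref{small}) we have $\int|du|^2\leq4\epsilon$. For every integer $m$ there is therefore $s_m\in[2m,2m+1]$ such that $u(\{s_m\}\times[0,1])$ has length at most $2\sqrt\epsilon$. Likewise there is $t_m\in(0,1)$ such that $u([s_m,s_{m+1}]\times\{t_m\})$ has length at most $4\sqrt\epsilon$. Let $u_j=z_j\circ u$, so that $|du_j|\leq|du|$. Let $\vartheta_j(s)$ be a continuous argument of $u_j(s,0)$ for $j$ odd, and of $u_j(s,1)$ for $j$ even.

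For $j$ odd, consider $u_j$ on the rectangle $[s_m,s_{m+1}]\times[0,t_m]$. The bottom side is mapped to $\gamma_r$. The other three sides have images of total length at most $8\sqrt\epsilon<\kappa/10$. So the image of the boundary avoids the disc $D$ of radius $\kappa$ about $0$. The image of the rectangle has area at most $2\epsilon$, so it misses a point of $D$. Hence the boundary has winding number zero about that point, and thus about $0$. It follows that
\begin{equation}\label{step}
|\vartheta_j(s_{m+1})-\vartheta_j(s_m)|\leq8\sqrt\epsilon/\kappa<1/10.
\end{equation}
For $j$ even the same holds, using the rectangle $[s_m,s_{m+1}]\times[t_m,1]$.

By (\ref{eps}), Lemma \ref{near} with $\kappa/10$ in place of $\eta$ applies to $u(s_m,0)$ and $\phi^{-1}u(s_m,1)$. So each difference $\vartheta_j(s_m)-\vartheta_k(s_m)$ is within $1/5$ of a multiple of $2\pi$. By (\ref{step}) this multiple does not depend on $m$. Along the paths $c_0,c_1$ at either end of the strip, all coordinates first move together and then stay in an arc of diameter at most $\kappa/10$. Therefore the $2n$ closed-up loops, traversed in the direction of increasing $s$, have the same winding number about $0$. The boundary orientation reverses the loops of even index, and the lemma follows from (\ref{diag}).
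\end{proof}

\begin{prop}\label{acyclic}
The complex $\overline C$ is acyclic.
\end{prop}
\begin{proof}
Let $Z=e^{\iota([\Delta])}$ and $S=\ZZ_2[Z^{\pm1}]$. By Lemma \ref{local}, $(C,d_0)=C'\otimes_SR$ for a complex $C'$ of free $S$-modules. The ring $R$ is free over $S$, with a basis given by any set of representatives of $G$. So $H(C,d_0)=H(C')\otimes_SR$ is a direct sum of copies of $H(C')$ indexed by $G$.

By (\ref{homotopy}), multiplication by $W$ is zero on this homology. For $\alpha\in H(C')$ we get $\sum_j\alpha\otimes e^{\ell_j}=0$. The $\ell_j$ are distinct in $G$, so $\alpha=0$. Thus $C'$ is acyclic, and the proposition follows from the exact sequence
\[0\longrightarrow C'\xrightarrow{\ 1+Z\ }C'\longrightarrow\overline C\longrightarrow0.\qedhere\]
\end{proof}

\subsection{A non-trivial Floer cycle}
Define unitary maps of $V$ by $(\rho_\tau p)(z)=p(e^{-i\tau}z)$. They preserve $\lambda$, fix $\Delta$ pointwise, and satisfy
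$$\rho_\theta L_0=L_1,\qquad\rho_{2\pi/n}L_0=L_0.$$
The value of $\lambda$ on the generator of this flow is $-F$, where $F(p)=\frac n2\sum_m m|a_m|^2$. The function $F$ is non-negative and vanishes exactly on the constants.

\begin{prop}\label{nonzero}
The homology of $\overline C$ is not zero.
\end{prop}
\begin{proof}
Choose a small Hamiltonian isotopy $\phi_\tau$, $0\leq\tau\leq2\pi/n$, with $\phi_0=\phi_{2\pi/n}=\mathrm{id}$ and $\phi_\theta=\phi$. Let $\chi:\RR\to[0,2\pi/n]$ be smooth and non-increasing, and equal to one of $0,\theta,2\pi/n$ near each end. We consider finite energy holomorphic maps $u:\RR\times[0,1]\to V$ with the moving boundary condition
\begin{equation}\label{moving}
u(s,0)\in L_0,\qquad u(s,1)=\phi_{\chi(s)}\rho_{\chi(s)}\,b(s),\quad b(s)\in L_0.
\end{equation}
The almost complex structure is generic and depends on the point of the domain. Near an end where $\chi=\theta$ it equals $J'_t$, and $u$ converges to a generator of $\overline C$. Near an end where $\chi=0$ or $2\pi/n$ it is standard; there both boundary arcs lie on $L_0$, and the singularity is removable.

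We first bound the area. On $L_0$ the form $\lambda$ has a primitive with values in $\RR/A\ZZ$, namely $\sum_kg(p(\zeta^k))$, where $g$ is a primitive of $\frac12\im(\bar z\,dz)$ on $\gamma_r$. This primitive is invariant under $\rho_{2\pi/n}$. Hence, if we put $\CA=0$ at a removable end, there is an integer $k(u)$ with
$$\int_\RR u(\cdot,0)^*\lambda-\int_\RR b^*\lambda=k(u)A+\CA(u(+\infty))-\CA(u(-\infty)).$$
This integer is a homotopy invariant and is additive under breaking. For a strip, that is for $\chi\equiv\theta$, it equals $\omega([u])/A$. Stokes' theorem gives
\begin{equation}\label{energy}
\int u^*\omega=k(u)A+\CA(u(+\infty))-\CA(u(-\infty))+\int_\RR\chi'(s)F(b(s))\,ds+o(1).
\end{equation}
The error is uniform in $u$ and $\chi$, and is absent if $\phi_\tau\equiv\mathrm{id}$. Since $\chi'\leq0$ and $F\geq0$, we obtain from (\ref{small})
$$0\leq\int u^*\omega\leq k(u)A+\epsilon.$$
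Thus $k(u)\geq0$ for every solution. We count only solutions with $k(u)=0$. They have area less than $A$, which is the least positive area of a disc on any of the tori in (\ref{moving}). So they do not bubble, they do not break at a removable end, and at the other ends they break only into solutions with $k=0$.

Let $Y=\{p\in L_0\mid p(1)=\gamma_r(0)\}$. This hypersurface meets $\Delta$ transversally in one point. Let $\xi\in\overline C$ be the sum of the limits $u(+\infty)$ of the rigid solutions for which $\chi$ goes from $2\pi/n$ to $\theta$ and $u(-\infty)\in Y$. Define $\xi':\overline C\to\ZZ_2$ by letting $\xi'(x)$ be the number of rigid solutions for which $\chi$ goes from $\theta$ to $0$ and $u(-\infty)=x$. The ends of the corresponding one-dimensional moduli spaces give
$$d_0\xi=0,\qquad\xi'\circ d_0=0.$$
By gluing, as in \cite{PSS}, $\xi'(\xi)$ is the number of rigid solutions with $u(-\infty)\in Y$ for a function $\chi$ which goes from $2\pi/n$ to $0$ and equals $\theta$ on a long interval. The area bound persists when we deform $\chi$ and shrink $\phi_\tau$ to the identity. So we may compute this number with $\phi_\tau\equiv\mathrm{id}$ and the standard complex structure, provided that the solutions are regular.

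In that case (\ref{energy}) reads $\int u^*\omega=\int\chi'F(b)\,ds\leq0$. Hence $u$ is constant and $F(u)=0$, so the moduli space is $\Delta$. The linearization at a point $a\in\Delta$ is a Riemann--Hilbert problem on the disc, whose boundary condition is the loop $\rho_\tau T_aL_0$, $0\leq\tau\leq2\pi/n$. Since $(\det\rho_\tau)^2=e^{-in(n-1)\tau}$, this loop has Maslov index $-(n-1)$, and the Fredholm index is $n-(n-1)=1$. The same use of Stokes' theorem shows that an element of the kernel is a constant vector of $T_aL_0$ on which $F$ vanishes. So the kernel is $T_a\Delta$ and the cokernel is zero. Therefore
$$\xi'(\xi)=\#(\Delta\cap Y)=1,$$
and the cycle $\xi$ is not a boundary.
\end{proof}

Propositions \ref{acyclic} and \ref{nonzero} contradict each other. This proves Theorem \ref{rect}.

\section{Examples}
\subsection{Quadrilaterals}
For $n=2$ and smooth $\gamma$, Theorem \ref{main} is the theorem of \cite{GL2}. Taking $\gamma$ to be a circle shows that the four points must be concyclic. Thin triangles show that a quadrilateral which is inscribed in every polygon must be an isosceles trapezoid (see \cite{M}). So Theorem \ref{rect} cannot hold for all concyclic sets.

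\subsection{The Hessian for a pinwheel}
We indicate why the whole function $W$ is needed. With signs and complex holonomies $e^{t_j}$, the difference of the two potentials of a pinwheel is $\sum_j(-1)^{j+1}e^{t_j}$. The pairs of local systems which agree along $\Delta$ are given near the origin by $\sum_j(-1)^{j+1}t_j=0$. On this hyperplane the function and its first derivatives vanish at the origin. Its Hessian is $\sum_j(-1)^{j+1}t_j^2$, which has rank $2n-2$ there. Thus the obstruction first appears in the quadratic form which gives the Clifford relations in \cite{C}. It is zero only for $n=1$, which is Example \ref{circle}.

\subsection{Prescribed poles}
Let $Q$ lie on the unit circle, and let $s$ be a polynomial of degree at most $n-1$ with no zero in the closed unit disc. The space $\{p/s\mid p\in V\}$ contains the constants, and it satisfies Lemma \ref{weights} with the weights $w_j|s(q_j)|^2$. It also satisfies Lemma \ref{real}, as one sees by applying the proof to $\im(p\bar s)$. The rest of Section \ref{sec:tori} is unchanged. So for every Jordan curve $\gamma$ of class $C^1$ there is a non-constant function $p/s$, with $p\in V$, which maps $Q$ into $\gamma$.

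\subsection{Monotone tori in $\CC^m$}
A smooth Jordan curve is a monotone Lagrangian torus in $\CC$, and Theorem \ref{clean} applies equally in higher dimensions.

\begin{theorem}
Let $T\subset\CC^m$ be a monotone Lagrangian torus, and let $Q$ be a set of $2n$ points on a circle, with $n\geq2$. Then there is a non-constant polynomial map $p:\CC\to\CC^m$ of degree at most $n-1$ with $p(Q)\subset T$.
\end{theorem}
\begin{proof}
By \cite{Bu}, the minimal Maslov number of $T$ is two. Let $A$ be the area of the classes of Maslov index two. For generic $J$ the pair $(T,J)$ is $A$-regular. Moreover $W_T\neq0$: otherwise the Floer differential would vanish on $H^1(T;\ZZ_2)$, and the Floer cohomology of the displaceable torus $T$ would be non-zero \cite{Bu}, \cite{BC}.

Define $L_0,L_1\subset V\otimes\CC^m$ as in Definition \ref{tori}, and give each the product of $n$ copies of $J$ in its own coordinates. With $\nu=wA$, a non-constant disc of area at most $\nu$ is non-constant in exactly one factor, which has $w_j=w$. We make the two structures standard outside a large compact set; by the monotonicity inequality this creates no new disc of area at most $\nu$. So both pairs are $\nu$-regular, and $W$ is the sum of the copies of $W_T$ in the factors with $w_j=w$.

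A tangent space of $T$ is a unitary image of $\RR^m$. So Lemma \ref{real} shows that $L_0$ and $L_1$ meet cleanly along the torus $K\cong T$ of constant maps. A non-zero element of $\iota H_1(K)\subset H_1(T)^{\oplus2n}$ has all its $2n\geq4$ components non-zero, while each exponent of $W$ has only one. Hence the exponents of $W$ remain distinct in $G$, and Theorem \ref{clean} shows that $L_0\cap L_1\neq K$.
\end{proof}

\end{document}
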